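# A short proof of a quasi-polynomial complexity bound for every polygonal billiard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scheglov proved that, for almost every triangle and every $\varepsilon>0$, the number $P_n$ of generalized diagonals with at most $n$ reflections is $O(e^{n^\varepsilon})$. We give a short elementary proof of a stronger statement: every triangle satisfies $P_n\le n^{\frac32\log_2 n+O(1)}$. The same argument gives $P_n\le e^{O(\log^2 n)}$ in every polygon.

## 1. Introduction

A *generalized diagonal* of a polygonal billiard is an orbit segment that runs from a vertex to a vertex and meets no vertex in between. Let $P_n$ be the number of oriented generalized diagonals with at most $n$ reflections.

### Previous results

Katok [8] proved that $P_n$ grows subexponentially. Other proofs of zero entropy were given by Galperin, Krüger and Troubetzkoy [3] and by Gutkin and Haydn [6]. Masur [11] proved that $P_n=O(n^2)$ when all angles are rational multiples of $\pi$. Katok [9] conjectured that $P_n=O(n^{2+\varepsilon})$ in every polygon.

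Scheglov proved explicit bounds for typical triangles. He first obtained $P_n=O(\exp(n^{\sqrt3-1+\varepsilon}))$ in [12], and then the following result.

**Theorem (Scheglov [13]).** *For Lebesgue almost every triangle and every $\varepsilon>0$ there is $C>0$ such that $P_n<Ce^{n^\varepsilon}$ for all $n$.*

To my knowledge, this is the best previous upper bound for almost every triangle, and [13] contains its only proof. See [10] and [14] for recent accounts. Krueger, Nogueira and Troubetzkoy [10] also show that a Baire generic polygon has $P_n=n^{2+o(1)}$ along a subsequence.

### New results

**Theorem 1.** *In every convex polygon with $k$ sides, for every $n\ge1$,*
$$
P_n\le k^3(n+1)\,2^{k\ell(\ell+1)/2},\qquad\text{where }\ell=\lceil\log_2 n\rceil .
$$

For $k=3$ this gives $P_n\le n^{\frac32\log_2 n+O(1)}$. Since $\log^2 n=o(n^\varepsilon)$, Scheglov's theorem follows, with no exceptional set and with a uniform constant.

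**Corollary.** *For every $\varepsilon>0$ there is $C>0$ such that $P_n<Ce^{n^\varepsilon}$ for every triangle and every $n$.*

Convexity can be removed.

**Theorem 2.** *For every $k$ there is $C_k$ such that $P_n\le \exp(C_k\log^2 n)$ for every polygon with $k$ vertices and every $n\ge2$. The polygon need not be convex or simply connected.*

These bounds are not polynomial, so they do not settle Katok's conjecture.

### The method

Code an orbit segment by the sequence of sides it hits. The directions in which a given code can be realized form an arc (Lemma 1). Each direction lies in only polynomially many of these arcs (Lemma 2). Two codes can be concatenated only if the outgoing arc of the first meets the incoming arc of the second. When two arcs meet, one contains the beginning of the other, so there are few such pairs (Lemma 3). Doubling the length therefore multiplies the number of codes by at most a polynomial factor.

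The proof in [13] uses the Kaloshin–Rodnianski theorem on small values of trigonometric polynomials, a Borel–Cantelli argument, and metric estimates for thin beams near a vertex. Several rounds of pigeonholing then give a bound along a subsequence, which is followed by an estimate on the gaps of that subsequence and an iterated improvement of the exponent. None of these steps is needed here. Section 2 is the complete proof of Theorem 1 and relies on no cited result.

Lemmas 1 and 2 are essentially known, and we prove them in the form we need. Lemma 1 is a form of Katok's observation [8] that the cells of the coding are convex. Lemma 2 is the polynomial bound on directional complexity due to Gutkin and Troubetzkoy [7]; see also the survey [5]. The polynomial count of directions behind it is used in [13] too. The link between codes and generalized diagonals is standard, and an exact formula is in [1].

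The new step is Lemma 3, which bounds the full complexity in terms of the directional complexity. The resulting recursion is analogous to Gusfield's $n^{O(\log n)}$ bound for parametric shortest paths [4] (see also [2]).

## 2. Proof of Theorem 1

Let $Q$ be a convex polygon with $k$ sides. Sides are taken without their endpoints, and an orbit stops if it reaches a vertex. Directions are elements of the circle $\mathbb R/2\pi\mathbb Z$.

A *word* of length $n\ge1$ is a sequence $w=s_1\dots s_n$ of sides at which some orbit makes $n$ consecutive reflections. Let $W_n$ be the set of words of length $n$, and put $p(n)=|W_n|$. Considering all orbit segments with word $w$, let

- $\operatorname{In}(w)$ be the set of their directions just before the first reflection;
- $\operatorname{Out}(w)$ be the set of their directions just after the last reflection.

Reversing time shows that $\bar w=s_n\dots s_1$ is a word and that $\operatorname{Out}(w)=\operatorname{In}(\bar w)+\pi$. We can therefore define the *directional complexity* by
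$$
d(n)=\max_\theta\#\{w\in W_n:\theta\in\operatorname{In}(w)\}
=\max_\theta\#\{w\in W_n:\theta\in\operatorname{Out}(w)\}.
$$

**Lemma 1.** *For every word $w$, the sets $\operatorname{In}(w)$ and $\operatorname{Out}(w)$ are open arcs of length at most $\pi$.*

*Proof.* By time reversal it suffices to treat $\operatorname{In}(w)$. Unfold along $w=s_1\dots s_n$: put $Q_0=Q$, and let $Q_i$ be the mirror image of $Q_{i-1}$ in its side $e_i$ corresponding to $s_i$.

An orbit segment with word $w$ unfolds to part of an oriented line that crosses each $e_i$ from $Q_{i-1}$ into $Q_i$. Conversely, for $1\le i<n$, any such line enters $Q_i$ through $e_i$ and leaves it through $e_{i+1}$. By convexity it stays inside $Q_i$ in between, so it folds back to an orbit segment with word $w$.

The lines with direction $\theta$ are the level sets of the linear function
$$
h_\theta(x,y)=y\cos\theta-x\sin\theta .
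$$
Let $a_i$ and $b_i$ be the left and right endpoints of $e_i$, as seen from inside $Q_{i-1}$. The line $\{h_\theta=t\}$ makes the required crossings exactly when
$$
h_\theta(b_i)<t<h_\theta(a_i)\qquad\text{for all } i. \tag{1}
$$
Such a $t$ exists exactly when $h_\theta(a_i-b_j)>0$ for all $i,j$. Since $w$ is a word, these conditions have a common solution. In particular $a_i\ne b_j$, so each condition defines an open half-circle of directions $\theta$. A nonempty finite intersection of open half-circles is an open arc of length at most $\pi$. ∎

**Lemma 2.** *For every $n\ge 1$ we have $d(n)\le kn^k+1$.*

*Proof.* Fix an initial direction $\theta$. Choose the axes so that the sides have directions $\varphi_1=0,\varphi_2,\dots,\varphi_k$. Reflection in the $j$-th side acts on directions by $\psi\mapsto2\varphi_j-\psi$. After reflections in the sides numbered $j_1,\dots,j_m$, the direction is
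$$
(-1)^m\bigl(\theta-2\varphi_{j_1}+2\varphi_{j_2}-\dots\pm2\varphi_{j_m}\bigr)
=(-1)^m\Bigl(\theta+2\sum_{j=2}^k c_j\varphi_j\Bigr),
$$
with integers $-\lceil m/2\rceil\le c_j\le\lfloor m/2\rfloor$. So at most $(m+1)^{k-1}$ directions can occur after exactly $m$ reflections.

The chords $Q\cap\{h_\theta=t\}$ that meet the interior of $Q$ are parametrized by an open interval of values of $t$. Follow the orbit that starts along each chord in direction $\theta$. Call the chord *singular* if this orbit runs into a vertex after $m$ reflections, for some $0\le m<n$. By retracing the orbit, we recover the chord from $m$, the vertex and the direction of arrival. Hence the number of singular chords is at most
$$
\sum_{m=0}^{n-1}k(m+1)^{k-1}\le kn^k .
$$

The remaining chords form at most $kn^k+1$ intervals. Each of these chords yields a word of length $n$, and every $w\in W_n$ with $\theta\in\operatorname{In}(w)$ arises in this way. The word is a locally constant function of $t$, because the inequalities (1) are strict. It is therefore constant on each interval. ∎

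**Lemma 3.** *For all $m,n\ge1$,*
$$
p(m+n)\le p(m)\,d(n)+d(m)\,p(n).
$$

*Proof.* Write a word of length $m+n$ as $uv$, with $u\in W_m$ and $v\in W_n$. For an orbit segment with word $uv$, the direction between reflections $m$ and $m+1$ lies in $\operatorname{Out}(u)\cap\operatorname{In}(v)$. So it suffices to count the pairs $(u,v)\in W_m\times W_n$ for which these two arcs meet.

Orient the circle counterclockwise. In each of the finitely many arcs $\operatorname{Out}(u)$ and $\operatorname{In}(v)$, mark a point that comes just after its initial endpoint, before the next endpoint of any of these arcs. If two arcs meet, their intersection begins at the initial endpoint of one of them. The marked point of that arc then lies in the other arc.

For each of the $p(m)$ words $u$, the marked point of $\operatorname{Out}(u)$ lies in $\operatorname{In}(v)$ for at most $d(n)$ words $v$. For each of the $p(n)$ words $v$, the marked point of $\operatorname{In}(v)$ lies in $\operatorname{Out}(u)$ for at most $d(m)$ words $u$. Adding the two counts proves the lemma. ∎

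*Proof of Theorem 1.* Put $M_\ell=\max\{p(n):1\le n\le2^\ell\}$, so that $M_0=k$. Let $\ell\ge1$. Every integer from $2$ to $2^\ell$ is a sum of two positive integers that are at most $2^{\ell-1}$. Lemmas 2 and 3 therefore give
$$
M_\ell\le2\bigl(k\,2^{k(\ell-1)}+1\bigr)M_{\ell-1}\le2^{k\ell}M_{\ell-1},
$$
where we used $2(k+1)\le2^k$ for $k\ge3$. Hence
$$
M_\ell\le k\,2^{k\ell(\ell+1)/2}.
$$

A generalized diagonal with $m$ reflections unfolds to the segment from a vertex of $Q_0$ to a vertex of $Q_m$. It is thus determined by its two end vertices and its word, which is empty if $m=0$. With $\ell=\lceil\log_2n\rceil$, we obtain
$$
P_n\le k^2\bigl(1+p(1)+\dots+p(n)\bigr)\le k^2(n+1)M_\ell\le k^3(n+1)\,2^{k\ell(\ell+1)/2}. \qquad ∎
$$

This also completes the proof of the Corollary and of Scheglov's theorem.

## 3. Arbitrary polygons

*Proof of Theorem 2.* Let $Q$ be a compact connected planar region bounded by disjoint simple closed polygonal curves, with $k$ vertices in total. Triangulate $Q$ without adding vertices, and let $T$ be the number of triangles. Summing angles gives $T\le2k$. An orbit that runs along an edge of the triangulation is just that edge. All other orbits meet the edges transversally.

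An *event* is the arrival of an orbit, from inside a triangle $\Delta$, at a side $s$ of $\Delta$. We record it by the letter $(\Delta,s)$. If $s\subset\partial Q$, the orbit reflects and continues in $\Delta'=\Delta$. Otherwise it continues straight into the adjacent triangle $\Delta'$.

Define words, $\operatorname{In}$, $\operatorname{Out}$, $p$ and $M_\ell$ as in Section 2, with events in place of reflections. Time reversal reverses the order of the letters and replaces each $(\Delta,s)$ by $(\Delta',s)$. This is again an involution $w\mapsto\bar w$ of $W_n$ with $\operatorname{Out}(w)=\operatorname{In}(\bar w)+\pi$, so $d(n)$ is defined as before. We now check the three lemmas.

*Lemma 1.* A word determines an unfolded chain $Q_0,\dots,Q_n$ of copies of the successive triangles visited. Each $Q_i$ is convex, and $Q_{i-1}$ and $Q_i$ lie on opposite sides of their common edge $e_i$. The proof used only these properties, so it applies.

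*Lemma 2.* Among $m$ events there are at most $m$ reflections. For a fixed initial direction $\theta$, the number of possible directions after $m$ events is therefore at most
$$
\sum_{r=0}^m(r+1)^{k-1}\le(m+1)^k .
$$
The chords of the triangles in direction $\theta$ form $T$ intervals. A chord whose orbit reaches a vertex after $m<n$ events is determined by $m$, the triangle corner reached and the direction of arrival. There are $3T$ corners, so there are at most $3Tn^{k+1}$ such chords. The word is constant on each remaining interval, and so
$$
d(n)\le T+3Tn^{k+1}\le4Tn^{k+1}.
$$

*Lemma 3.* The statement and proof are unchanged, with events in place of reflections.

It follows that $M_0=3T$ and $M_\ell\le8T\,2^{(k+1)(\ell-1)}M_{\ell-1}$. Hence $\log M_\ell=O(\ell^2)$ for $\ell\ge1$, with a constant depending only on $k$.

A generalized diagonal with at most $n$ reflections consists of at most $n+1$ straight pieces. Each piece crosses each triangle at most once, so the diagonal has at most $T(n+1)$ events. By unfolding, it is determined by its end vertices and its word. (For an edge of the triangulation, the word is empty.) Thus, for $n\ge2$,
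$$
P_n\le k^2\Bigl(1+\sum_{m=1}^{T(n+1)}p(m)\Bigr)\le\exp(C_k\log^2n). \qquad ∎
$$

## References

1. J. Cassaigne, P. Hubert, S. Troubetzkoy, *Complexity and growth for polygonal billiards*, Ann. Inst. Fourier 52 (2002), 835–847.
2. K. Gajjar, J. Radhakrishnan, *Parametric shortest paths in planar graphs*, Proc. 60th IEEE Symposium on Foundations of Computer Science, 2019.
3. G. Galperin, T. Krüger, S. Troubetzkoy, *Local instability of orbits in polygonal and polyhedral billiards*, Comm. Math. Phys. 169 (1995), 463–473.
4. D. Gusfield, *Sensitivity analysis for combinatorial optimization*, Ph.D. thesis, University of California, Berkeley, 1980.
5. E. Gutkin, *Billiard dynamics: an updated survey with the emphasis on open problems*, arXiv:1301.2547.
6. E. Gutkin, N. Haydn, *Topological entropy of polygon exchange transformations and polygonal billiards*, Ergodic Theory Dynam. Systems 17 (1997), 849–867.
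7. E. Gutkin, S. Troubetzkoy, *Directional flows and strong recurrence for polygonal billiards*, in: International Conference on Dynamical Systems (Montevideo, 1995), Pitman Res. Notes Math. Ser. 362, Longman, 1996.
8. A. Katok, *The growth rate for the number of singular and periodic orbits for a polygonal billiard*, Comm. Math. Phys. 111 (1987), 151–160.
9. A. Katok, *Five most resistant problems in dynamics*, lecture notes.
10. T. Krueger, A. Nogueira, S. Troubetzkoy, *On the complexity of polygonal billiards*, arXiv:2312.04133.
11. H. Masur, *The growth rate of trajectories of a quadratic differential*, Ergodic Theory Dynam. Systems 10 (1990), 151–176.
12. D. Scheglov, *Growth of periodic orbits and generalized diagonals for typical triangle billiards*, arXiv:1202.1244.
13. D. Scheglov, *Complexity growth of a typical triangular billiard is weakly exponential*, arXiv:1208.4679.
14. S. T. Shrestha, J. Wang, *Complexity of billiards in polygons associated to hyperbolic $(p,q)$-tilings*, arXiv:2605.14030.
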